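\documentclass[12pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newenvironment{proof}[1][Proof]{\par\noindent{\bf #1:} }{\hspace*{\fill}$\blacksquare$\par\medskip}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\sT}{\mathsf T}
\newcommand{\sR}{\mathsf R}
\newcommand{\sQ}{\mathsf Q}
\newcommand{\sM}{\mathsf M}
\newcommand{\sP}{\mathsf P}
\newcommand{\sU}{\mathsf U}
\newcommand{\bP}{\mathbf P}
\newcommand{\bk}{\mathbf k}
\newcommand{\bx}{\mathbf x}
\newcommand{\tO}{\widetilde O}
\newcommand{\tnu}{\widetilde\nu}
\newcommand{\fr}{\mathfrak r}
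\newcommand{\ft}{\mathfrak t}

\title{Moderate Deviations and Non-equilibrium Fluctuations for 2-D Landau--Lifshitz--Navier--Stokes Equations at Fixed Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the two-dimensional Navier--Stokes equations with thermal noise, ultraviolet cut-off $N$ and a fixed coupling constant, started from a smooth non-equilibrium profile. After a logarithmic rescaling, we prove a moderate deviation principle around the deterministic Navier--Stokes flow at every speed between $1$ and $\log N$, and the corresponding central limit theorem. The weak convergence method is applied to corrected Fourier modes. The main estimate determines the effective viscosity up to a relative error $(\log\log N)^C/\log N$.
\end{abstract}

\noindent\textbf{AMS Subject Classification}: Primary 60H15; Secondary 60F10, 60F05, 82C31.

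\medskip
\noindent\textbf{Key Words:} Moderate deviations; Fluctuating hydrodynamics; Critical dimension; Effective viscosity; Weak convergence method.

\section{Introduction}

In the fluctuating hydrodynamics of Landau and Lifshitz, the velocity of an incompressible fluid at positive temperature obeys
\begin{equation}\label{LL}
\partial_tv-\Delta v+g\,(v\cdot\nabla)v+\nabla P=\sqrt2\,(-\Delta)^{1/2}\dot W,\qquad \nabla\cdot v=0 .
\end{equation}
Here $P$ is the pressure, $\dot W$ is a space-time white noise and $g>0$ is the coupling constant. In dimension two this equation is invariant under diffusive scaling, and it needs an ultraviolet cut-off.

We work on $\mathbb T^2=(\mathbb R/2\pi\mathbb Z)^2$ with normalised Lebesgue measure. Let $H$ be the space of real, mean-zero, divergence-free $L^2$ fields, with norm $|\cdot|$ and inner product $(\cdot,\cdot)$. We write
\[
u=\sum_{k\in\mathbb Z^2\setminus\{0\}}u_k\,\frac{ik^\perp}{|k|}e^{ik\cdot x},\qquad u_{-k}=\overline{u_k},\qquad \|u\|_{H^s}^2=\sum_k|k|^{2s}|u_k|^2 .
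\]
Let $\Pi_r$ be the projection onto the modes $|k|\le r$, and $H_r=\Pi_rH$. Put $A=-\Delta$, $B(u,v)=P_H((u\cdot\nabla)v)$ and $B(u)=B(u,u)$, where $P_H$ is the Leray projection. Fix a Lipschitz function $\rho:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Let $\rho_N$ be the Fourier multiplier $\rho(|k|/N)$, and $B_N(v)=\rho_NB(\rho_Nv)$. The regularised form of \eqref{LL} is
\begin{equation}\label{micro}
dv=-Av\,dt-gB_N(v)\,dt+\sqrt2A^{1/2}dW,
\end{equation}
where $W$ is a standard Wiener process in $H_N$. By scaling, \eqref{micro} describes one fixed fluid, with cut-off $1$, in a box of side $2\pi N$. We keep $g$ fixed and do not assume that it is small.

Set
\[
L=\log N,\qquad \tau=\frac1{g\sqrt L},\qquad u^N(t)=L^{-1/2}v(\tau t).
\]
Given a smooth $u_0\in H$, we start from the local equilibrium with profile $u_0$. Then, with a new Wiener process,
\begin{equation}\label{SNS}
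\begin{cases}
du^N=-\tau Au^Ndt-B_N(u^N)dt+\sqrt{2\tau/L}\,A^{1/2}dW,\\
u^N(0)=\Pi_Nu_0+L^{-1/2}\xi,
\end{cases}
\end{equation}
where $\xi$ is an independent standard Gaussian vector in $H_N$. The viscosity $\tau$ in \eqref{SNS} tends to zero. However, the long-time tails of Alder and Wainwright \cite{AW} and the renormalisation group calculation of Forster, Nelson and Stephen \cite{FNS} predict that thermal motion multiplies it by a factor of order $\sqrt L$. The flow to compare with is therefore the smooth solution of
\begin{equation}\label{NS}
\partial_tu^0+\nu_*Au^0+B(u^0)=0,\qquad u^0(0)=u_0,\qquad \nu_*=\sqrt{\pi/2}.
\end{equation}
Our subject is the behaviour on a fixed interval $[0,T]$ of
\[
Y^N=(u^N-u^0)/a_N .
\]
The choice $a_N=L^{-1/2}$ is the scale of the central limit theorem (CLT). The moderate deviation principle (MDP) concerns the scales
\begin{equation}\label{scale}
a_N\to0,\qquad p=p_N:=a_N^2L\to\infty .
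\end{equation}

For noise that is regular in space, the MDP for the 2-D Navier--Stokes equations was proved by Wang, Zhai and Zhang \cite{WZZ} in the Gaussian case and by Dong, Xiong, Zhai and Zhang \cite{DXZZ} in the L\'evy case. Gess, Heydecker and Wu \cite{GHW} studied large deviations for the three-dimensional version of \eqref{LL}, with a noise intensity that is polynomially small in the cut-off. In these works the noise does not change the viscosity. For lattice gases in dimension three it does, by a finite amount; see Esposito, Marra and Yau \cite{EMY} and Quastel and Yau \cite{QY}. Landim, Ram\'irez and Yau \cite{LRY} showed that the corresponding coefficient diverges in dimension two.

For \eqref{LL} in dimension two, Cannizzaro and Kiedrowski \cite{CK}, Jin and Perkowski \cite{JP}, and Kotitsas, Romito, Yang and Zhu \cite{KRYZ} treated stationary solutions at weak coupling, $g\asymp L^{-1/2}$. The last two papers identify the Gaussian limit. At fixed coupling, Gaussian limits near equilibrium were obtained for the 2-D stochastic Burgers equation by Cannizzaro, Moulard and Toninelli \cite{CMT} (see also \cite{CKM}), and for the 2-D asymmetric exclusion process by Moulard \cite{M}. For a diffusion in a critically correlated incompressible drift, see \cite{CMOW,ABK}.

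Fluctuations around a non-trivial flow raise two further difficulties. First, a relative error $\delta$ in the viscosity moves the flow by $\delta$. It is therefore not enough to know the effective viscosity to leading order: the relative error must be $o(L^{-1/2})$, although the only small parameter is logarithmic. Second, the law of \eqref{SNS} has entropy of order $L$ with respect to the stationary law, so equilibrium estimates at the CLT scale do not carry over. We know of no earlier non-equilibrium CLT or MDP at fixed coupling for a system of this kind in its critical dimension.

We prove the MDP for \eqref{SNS} in the whole range \eqref{scale}, and also the CLT. The strategy comes from \cite{DXZZ}, which builds on \cite{BDG}: one perturbs the noise by a control of moderate cost, separates from the controlled solution the pieces that vanish, and identifies the rest with the linearised Navier--Stokes equation. Here that decomposition fails for the Fourier modes themselves, since the nonlinearity produces all of the limiting viscosity and noise. We apply it to modes with a corrector added, in the spirit of Landim and Yau \cite{LY}. The main new step is to construct correctors of degree only $(\log\log N)^C$. Scales then decouple over very short ranges, which gives the relative error $(\log\log N)^C/L$ for the viscosity (Proposition \ref{visc}). The same correctors give a stability estimate around $u^0$ (Proposition \ref{stab}).

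Section 2 contains the variational criterion and the Gaussian calculus that we use. The main results are stated and proved in Section 3.

Constants $c,C$ may depend on $g,\rho,T,u_0$ and on the bound $M$ for the controls, but not on $N$, which is always large. We put
\[
\Lambda=\log L,\qquad \kappa=\Lambda^8,\qquad n=\lfloor\Lambda^{15}\rfloor,\qquad b=\Lambda^{17}.
\]
We write $\tO(x)$ for a quantity bounded by $\Lambda^Cx$, and $\Theta$ for any factor of size $\exp(O(\Lambda^{16}))$. A quantity is \emph{negligible} if it is $O(L^{-j})$ for every $j$. Thus $L^{Cn}\le\Theta$, and $\Theta e^{-cb}$ is negligible.

\section{Preliminaries}

\subsection{Controlled Wiener process}

Let $W$ run on $[-1,T]$, with $W(-1)=0$ and $\xi=W(0)$. Then $\eta=\sqrt L\,u^N$ is a functional of $W$. Let $\mathcal U_N^M$ be the set of progressively measurable $H_N$-valued processes $h$ with $\|h\|^2:=\int_{-1}^T|h|^2dt\le M$ almost surely. Replacing $W$ by $W+\sqrt p\int_{-1}^\cdot h$ turns $\eta$ and $Y^N$ into processes $\eta^h$ and $Y^{N,h}$.

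Let $\bP^h$ be the law of $\eta^h$, and let $\bP$ be the law of $\eta$ when $u_0=0$. Girsanov's theorem and the Cauchy--Schwarz inequality give, for every event $O$ and $h\in\mathcal U^M_N$,
\begin{equation}\label{transfer}
\bP^h(O)\le e^{Mp/2}\,\bP^0(O)^{1/2},\qquad \bP^0(O)\le e^{L|u_0|^2/2}\,\bP(O)^{1/2}.
\end{equation}
We say that an event holds \emph{with overwhelming probability} (w.o.p.) if its complement has $\bP$-probability at most $\exp(-L^2+O(L))$. An intersection of $N^C$ such events, with uniform bounds, is again such an event. If $p\le L$, its $\bP^h$-probability tends to $1$ by \eqref{transfer}.

\subsection{A general moderate deviation result}

Let $\mathbb U=C([0,T];H^{-8})$ and $\mathbb H=H\times L^2([0,T];H)$. Given $\mathcal G_0:\mathbb H\to\mathbb U$, define
\begin{equation}\label{I}
I(y)=\inf\{\tfrac12\|\zeta\|_{\mathbb H}^2:\ \mathcal G_0(\zeta)=y\},\qquad\inf\emptyset=\infty .
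\end{equation}
We need a variant of the criterion of \cite{BDG} in which the limiting control need not be the weak limit of the original ones.

\medskip
\noindent{\bf Condition MDP.} There are numbers $\delta_N\to0$ for which the following hold.
\begin{itemize}
\item[\bf(MDP-1)] $\mathcal G_0$ is continuous on each ball of $\mathbb H$ equipped with the weak topology.
\item[\bf(MDP-2)] For all $M$ and $h^N\in\mathcal U^M_N$ there are random $\zeta^N\in\mathbb H$ such that $\|\zeta^N\|_{\mathbb H}\le(1+\delta_N)\|h^N\|$ and $Y^{N,h^N}-\mathcal G_0(\zeta^N)\to0$ in probability.
\item[\bf(MDP-3)] For each $\zeta\in\mathbb H$ there are controls $h^N$ such that $\|h^N\|\le(1+\delta_N)\|\zeta\|_{\mathbb H}$ and $Y^{N,h^N}\to\mathcal G_0(\zeta)$ in probability.
\end{itemize}

\begin{thm}\label{crit}
Under \eqref{scale} and Condition MDP, $\{Y^N\}$ satisfies a large deviation principle in $\mathbb U$ with speed $p_N$ and good rate function $I$.
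\end{thm}
\begin{proof}
The level sets of $I$ are compact by (MDP-1). For bounded Lipschitz $f:\mathbb U\to\mathbb R$, the formula of Bou\'e and Dupuis \cite{BoD} states that
\[
-p^{-1}\log\mathbb E\,e^{-pf(Y^N)}=\inf_h\mathbb E\big[\tfrac12\|h\|^2+f(Y^{N,h})\big].
\]
By stopping, the infimum changes by at most $\delta$ when it is restricted to $\mathcal U^M_N$, where $M$ depends only on $\delta$ and $\sup|f|$. Hence the lower limit is at least $\inf(I+f)$ by (MDP-2), and the upper limit is at most $\inf(I+f)$ by (MDP-3). This Laplace principle implies the assertion; see \cite[Chapter 1]{BuD}.
\end{proof}

\subsection{The generator}

We use the chaos representation of the generator, as in \cite{GP,CGT}. See \cite{J} for the product formula and hypercontractivity.

Let $\mu$ be the standard Gaussian measure on $H_N$. Write $\la\cdot,\cdot\ra$ for the inner product of the complex space $L^2(\mu)$, antilinear in its first argument. An element of the $d$-th chaos has the form $(d!)^{-1/2}\sum_{\bk} f(\bk)\,{:}\eta_{k_1}\cdots\eta_{k_d}{:}$ with $f$ symmetric, and we identify it isometrically with its kernel $f\in\ell^2$. It has \emph{total momentum} $k$ if $f$ is supported on $\{\sum k_i=k\}$. Let
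\[
a_k=\partial/\partial\eta_k,\qquad a_k^*=\eta_k-a_{-k},\qquad E=\sum_k|k|^2a_k^*a_k,\qquad\Gamma(F,G)=\sum_k|k|^2\,\overline{a_kF}\,a_kG .
\]
The operator $E$ multiplies kernels by $E(\bk)=\sum|k_i|^2$. We put $\|F\|_s=\|E^{s/2}F\|_{L^2(\mu)}$ and $\Gamma(F)=\Gamma(F,F)$, so that $\int\Gamma(F)d\mu=\|F\|_1^2$.

A direct computation gives $-gB_N(\eta)_k=\sum_{l+m=k}c(l,m)\eta_l\eta_m$, where, with $k=l+m$ and $\hat k=k/|k|$,
\begin{equation}\label{c}
c(l,m)=g|k|\;\frac{l^\perp\cdot\hat k}{|l|}\;\frac{(m-l)\cdot\hat k}{2|m|}\;\rho\Big(\frac{|l|}N\Big)\rho\Big(\frac{|m|}N\Big)\rho\Big(\frac{|k|}N\Big).
\end{equation}
We set $c=0$ if $l$, $m$ or $k$ vanishes. This function is real, symmetric and rotation invariant. Taking $|l|\le|m|$ shows that $|c(l,m)|\le g|l+m|$.

The generator of $\eta$ is $\tau\cL$, where $\cL=-E+\cA$ and $\cA=\sum c(l,m)\eta_l\eta_ma_{l+m}$. The vector field $B_N$ on $H_N$ has zero divergence, and $(B_N(\eta),\eta)=0$. Hence solutions are global, $\cA$ is skew-symmetric, $\bP$ is stationary, and its time reversal has generator $\tau\cL^*$. The part of $\cA$ that raises the order is $\cA_+=\sum c(l,m)a_l^*a_m^*a_{l+m}$, so skew-symmetry gives $\cA=\cA_+-\cA_+^*$. On the $d$-th chaos,
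\begin{equation}\label{A+}
(\cA_+f)(\bk)=\frac2{\sqrt{d+1}}\sum_{1\le i<j\le d+1}c(k_i,k_j)f(\bk^{ij}),
\end{equation}
where $\bk^{ij}$ is obtained from $\bk$ by replacing the pair $k_i,k_j$ by its sum. With $\sP F(\eta)=F(-\eta)$ we have $\cL^*=\sP\cL\sP$.

\begin{lem}\label{path}
Let $F$ be a polynomial of degree $d\le2n$, and let $q=L^2$. Then w.o.p.
\[
\sup_{t\le T}|F(\eta(t))|\le6L^d\|F\|_0 .
\]
If $F$ has mean zero, then w.o.p.
\[
\sup_{t\le T}\Big|\int_0^tF(\eta(s))ds\Big|\le L^2\|\Gamma(E^{-1}F)\|_{L^{q/2}(\mu)}^{1/2}\le\Theta\|F\|_{-1}.
\]
\end{lem}
\begin{proof}
Hypercontractivity gives $\|F\|_{L^q}\le L^d\|F\|_0$ and $\|\Gamma(F)\|_{L^{q/2}}^{1/2}\le L^d\|F\|_1$. By \eqref{A+}, $\|\cL F\|_0+\|F\|_1\le N^3\|F\|_0$. Apply It\^o's formula and the Burkholder--Davis--Gundy inequality, whose constant for continuous martingales is $C\sqrt q$. The supremum of $|F(\eta)|$ over an interval of length $N^{-10}$ then has $L^q(\bP)$ norm at most $2L^d\|F\|_0$. Markov's inequality and a union bound give the first claim.

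The second is the It\^o trick of \cite{GJ}. Add It\^o's formulas for $E^{-1}F$ along the process and along its time reversal. This writes $2\tau\int_0^tF\,ds$ as a forward martingale plus an increment of a backward martingale, each with bracket $2\tau\int\Gamma(E^{-1}F)ds$. The same two inequalities apply, and $\sqrt{q/\tau}=o(L^2)$.
\end{proof}

\section{Moderate Deviation Principles}

Let $\mathfrak L_ty=\nu_*Ay+B(u^0(t),y)+B(y,u^0(t))$ be the linearisation of \eqref{NS}. Our main result is the following.

\begin{thm}\label{main}
Let $g>0$, let $u_0\in H$ be smooth, and assume \eqref{scale}. Then $\{Y^N\}$ satisfies a large deviation principle in $C([0,T];H^{-8})$ with speed $a_N^2\log N$ and good rate function
\[
I(y)=\inf\Big\{\frac12|x|^2+\frac12\int_0^T|h(t)|^2dt\Big\}.
\]
The infimum runs over all $(x,h)\in\mathbb H$ such that
\begin{equation}\label{skel}
\partial_ty+\mathfrak L_ty=\sqrt{2\nu_*}\,A^{1/2}h,\qquad y(0)=x .
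\end{equation}
\end{thm}
\begin{proof}
We apply Theorem \ref{crit}, with $\mathcal G_0$ the solution map of \eqref{skel}. Proposition \ref{mdp1} gives (MDP-1), and Proposition \ref{mdp2} gives (MDP-2) and (MDP-3).
\end{proof}

The same estimates cover the endpoint $p=1$. The proof of the next theorem is at the end of the section.

\begin{thm}\label{clt}
Let $g>0$ and let $u_0\in H$ be smooth. Then $\sqrt{\log N}\,(u^N-u^0)$ converges in law in $C([0,T];H^{-8})$ to the solution of
\[
dz+\mathfrak L_tz\,dt=\sqrt{2\nu_*}\,A^{1/2}dW,
\]
where $W$ is a cylindrical Wiener process on $H$ and $z(0)$ is an independent white noise on $H$.
\end{thm}

Neither limit depends on $g$ or $\rho$. We have not tried to optimise the Sobolev index.

For $f\in C([0,T];H^{-7})$, let $\mathcal Kf$ be the solution $y$ of $y(t)+\int_0^t\mathfrak L_sy(s)ds=f(t)$. Since $u^0$ is smooth, $\mathfrak L_t-\nu_*A$ is bounded from $H^s$ to $H^{s-1}$ for every $s$. The difference $y-f$ solves a linear parabolic equation with force $-\mathfrak Lf\in L^2([0,T];H^{-9})$. The usual energy estimate therefore shows that $\mathcal K$ is a well-defined bounded linear map into $\mathbb U$. Moreover,
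\[
\mathcal G_0(x,h)=\mathcal K\Big(x+\sqrt{2\nu_*}A^{1/2}\int_0^\cdot h\,ds\Big).
\]

\begin{prop}\label{mdp1}
Condition {\rm(MDP-1)} holds.
\end{prop}
\begin{proof}
The argument of $\mathcal K$ above is a bounded linear function of $(x,h)$ with values in $C^{1/2}([0,T];H^{-1})$. This space embeds compactly in $C([0,T];H^{-7})$, so $\mathcal G_0$ is a compact linear map.
\end{proof}

To verify the other two conditions, we first study the resolvent of $\cL$. Let $\cF$ be the sum of the chaoses of order at least $2$. Split
\[
E^{-1/2}\cA_+E^{-1/2}=J+J',
\]
where $J'$ is obtained by inserting the factor $\rho\big(\frac18\sqrt{E(\bk)/E(\bk^{ij})}\big)$ in \eqref{A+}. We regard $J,J'$ as operators on $\cF$, so their adjoints vanish on the second chaos. Define the multipliers
\[
\ell=\log_+(N/\sqrt E),\qquad w=(\kappa^2+2\beta\ell)^{1/2},\qquad\text{where }\beta=\pi g^2/4 .
\]
A splitting of this type is used in \cite{CMT}, and $w$ is a version of the diagonal approximations in \cite{CGT,CMT}.

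\begin{lem}\label{split}
{\rm(i)} On the $d$-th chaos, $\|J'\|^2\le Cd\log(ed)$.

{\rm(ii)} If $\vartheta:[0,\infty)\to[0,\infty)$ is non-increasing, then $J^*\vartheta(\ell)J$ is a multiplier. It equals $\beta\int_0^\ell\vartheta+O(\vartheta(0))$, uniformly in the order of the chaos.
\end{lem}
\begin{proof}
(i) Apply the Cauchy--Schwarz inequality to the sum in \eqref{A+}, with the weights $|k_i|^2+|k_j|^2$, which add up to $dE(\bk)$. By symmetry,
\[
\|J'f\|_0^2\le Cd\sum_{\bx}|f(\bx)|^2\sum_{i=1}^d\frac{|x_i|^2}{E(\bx)}\sum_{\substack{l+m=x_i\\|l|^2\le64E(\bx)}}\frac1{|l|^2+|m|^2}.
\]
With $s_i=|x_i|^2/E(\bx)$, the last sum is at most $C\log(e/s_i)$. Since $\sum s_i=1$, we have $\sum s_i\log(e/s_i)\le\log(ed)$.

(ii) In a non-zero term of $Jf(\bk)$ we have $E(\bk)>16E(\bk^{ij})$. This forces $|k_i|^2,|k_j|^2>E(\bk^{ij})$, so $k_i,k_j$ are strictly longer than all the other momenta. Thus at most one pair contributes for each $\bk$, and $J^*\vartheta(\ell)J$ multiplies $f(\bx)$ by
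\[
\frac2{E}\sum_i\sum_{l+m=x_i}\frac{c(l,m)^2}{E'}\Big(1-\rho\big(\tfrac18\sqrt{E'/E}\big)\Big)^2\vartheta(\ell').
\]
Here $E=E(\bx)$, and $E',\ell'$ are the values after $x_i$ is replaced by $l,m$. Only $\sqrt E<|l|\le N$ contributes, and the terms outside $C\sqrt E\le|l|\le N/C$ give $O(\vartheta(0))$. Inside that range all cut-off factors equal $1$, $\ell'=\log(N/|l|)+O(1)$, and by \eqref{c}
\[
\frac{c(l,m)^2}{E'}=\frac{g^2|x_i|^2}{8|l|^2}\Big(\sin^22\alpha+O\big(\sqrt E/|l|\big)\Big),
\]
where $\alpha$ is the angle between $l$ and $x_i$. The error term contributes $O(\vartheta(0))$. So do the passage from the sum to an integral and, by monotonicity, the $O(1)$ shift in $\ell'$. Polar coordinates give the constant $2\cdot\frac{g^2}8\cdot\pi=\beta$.
\end{proof}

Let $\sT_1=J-J^*$, and let $\sT_2$ be the compression of $J'-J'^*$ to the orders $2,\dots,n$. By Lemma \ref{split}, $\|\sT_1\|\le C\sqrt L$ and $\|\sT_2\|\le\kappa/2$. Put
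\[
\sT=\sT_1+\sT_2,\qquad\sR=(1-\sT)^{-1}=(1+\sT)(1-\sT^2)^{-1}.
\]
If $F\in\cF$ has degree less than $n$, the projection of $\cL F$ onto $\cF$ is $-E^{1/2}(1-\sT)E^{1/2}F$. The operator $\sT$ is skew-adjoint and exchanges even and odd functions. Hence $\|\sR\|\le1$, and
\begin{equation}\label{parity}
\begin{aligned}
\la f,\sR f'\ra&=\la\sR f,f'\ra=\la\sR f,\sR f'\ra&&\text{if $f,f'$ have the same parity},\\
\la f,\sR f'\ra&=-\la\sR f,f'\ra&&\text{if $f,f'$ have opposite parities}.
\end{aligned}
\end{equation}

\begin{lem}\label{apriori}
If $f$ lies in the second or the third chaos, then $\|\sR f\|_0^2\le C\kappa\la f,w^{-1}f\ra$. In the second chaos, also $\|\sR f\|_0^2\ge c\kappa^{-1}\la f,w^{-1}f\ra$.
\end{lem}
\begin{proof}
By Lemma \ref{split}(ii), $J^*J\le w^2/2$, and $\mathsf d:=w-\kappa-J^*w^{-1}J$ has norm $O(1/\kappa)$. Thus
\begin{equation}\label{factor}
\|Jw^{-1}\|\le2^{-1/2},\qquad\sM:=(w+J^*)w^{-1}(w-J)=\kappa+\mathsf d-\sT_1 .
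\end{equation}
Since $\|\sT_2\|\le\kappa/2$, we have $1-\sT^2\le2(\kappa^2-\sT_1^2)\le4\kappa^2(1-\sT^2)$. Inverting these inequalities gives
\[
\tfrac12\|(\kappa-\sT_1)^{-1}f\|_0^2\le\|\sR f\|_0^2\le2\kappa^2\|(\kappa-\sT_1)^{-1}f\|_0^2 .
\]
Because $\mathsf d$ is small, the three numbers $\kappa\|(\kappa-\sT_1)^{-1}f\|_0^2$, $\kappa\|\sM^{-1}f\|_0^2$ and ${\rm Re}\la f,\sM^{-1}f\ra$ are comparable. For our $f$ we have $(w\mp J^*)^{-1}f=w^{-1}f\pm w^{-1}J^*w^{-1}f$, so
\[
\la f,\sM^{-1}f\ra=\la f,w^{-1}f\ra-\|w^{-1/2}J^*w^{-1}f\|_0^2 .
\]
The last term vanishes in the second chaos.
\end{proof}

Call an operator \emph{admissible} if it is a real non-commutative polynomial in $J,J^*,J',J'^*,w,w^{-1}$ of degree $O(\Lambda^{14})$, and the absolute values of its coefficients add up to at most $\Theta$. Such operators preserve total momentum and commute with complex conjugation of functions.

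\begin{lem}\label{expand}
There is an admissible $\sQ$ such that, for unit vectors $f$ of the second chaos, $\sQ f-\sR f$ and $f-(1-\sT)\sQ f$ have uniformly negligible norms, and $f-(1-\sT)\sQ f$ is even.
\end{lem}
\begin{proof}
We use the splitting identity of Peaceman and Rachford \cite{PR}. With
\[
C_1=(\kappa-\sT_1)^{-1}(\kappa+\sT_1),\qquad C_2=(\kappa-1+\sT_2)(\kappa+1-\sT_2)^{-1},
\]
we have $2\kappa(1-\sT)=(\kappa-\sT_1)(1-C_1C_2)(\kappa+1-\sT_2)$. By the spectral theorem, $C_1$ is unitary and $\|C_2\|\le1-1/\kappa$. Therefore
\[
\sR=2\kappa(\kappa+1-\sT_2)^{-1}\sum_{j\ge0}(C_1C_2)^j\,(\kappa-\sT_1)^{-1}.
\]
Keep $\lceil\kappa\Lambda^2\rceil$ terms of this series. Replace $(\kappa+1-\sT_2)^{-1}$ by $\lceil\Lambda^2\rceil$ terms of its Neumann series. Do the same for $(\kappa-\sT_1)^{-1}=\sum_j(\sM^{-1}\mathsf d)^j\sM^{-1}$ and then, using \eqref{factor}, for the two inverses in $\sM^{-1}=(w-J)^{-1}w(w+J^*)^{-1}$. Each truncation has error at most $L^Ce^{-c\Lambda^2}$, which is negligible. Since $C_1,C_2$ are contractions, the total error is negligible too.

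The resulting polynomial has degree $O(\kappa\Lambda^6)=O(\Lambda^{14})=o(n)$, and the sum of its coefficients in absolute value is at most $\Theta$. On the second chaos the compression in $\sT_2$ therefore has no effect, and we drop it. Let $\sQ_0$ consist of the monomials that preserve parity, and set $\sQ=(1+\sT)\sQ_0$, again without the compression. Then $\sQ_0f$ approximates the even part $(1-\sT^2)^{-1}f$ of $\sR f$, and $(1-\sT)\sQ f=(1-\sT^2)\sQ_0f$ is even.
\end{proof}

For $0<|k|\le N$ and $R\ge1$, put
\[
\varphi_k=|k|^{-1}E^{-1/2}\cA\eta_k,\qquad\varphi_k^R=\big(1-\rho(\sqrt E/R)\big)\varphi_k,\qquad\ell_R=\log(N/R).
\]
The kernels $\varphi_k,\varphi_k^R$ lie in the second chaos, have total momentum $k$, and are bounded by $CE^{-1/2}$. In particular their norms are $O(\sqrt L)$. The computation in Lemma \ref{split}(ii) shows that, for $|k|\le R\le N$,
\begin{equation}\label{oneloop}
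\la\varphi_k,\varphi_k^R\ra=\beta\ell_R+O(1),\qquad\la\varphi_k^R,w^{-1}\varphi_k^R\ra=(\kappa^2+2\beta\ell_R)^{1/2}-\kappa+O(1).
\end{equation}

For a kernel $f$ in $d\ge2$ variables, not necessarily symmetric, define
\[
[f]=\max_{\emptyset\ne S\subsetneq\{1,\dots,d\}}\ \max_x\big\|f\,1_{\{\sum_{i\in S}k_i=x\}}\big\|_{\ell^2}.
\]
Taking $S$ to be a single point and summing over $x$ gives
\begin{equation}\label{low}
\|E^{-1/2}f\|_{\ell^2}\le C\sqrt L\,[f],\qquad\|f1_{\{|k_i|\le s\}}\|_{\ell^2}\le Cs[f].
\end{equation}
For a polynomial, $[\,\cdot\,]$ denotes the maximum over its components of order at least $2$.

\begin{lem}\label{spread}
If $\sQ'$ is admissible, then $[\sQ'\varphi_k^R]\le\Theta/R$.
\end{lem}
\begin{proof}
On kernels with all $0<|k_i|\le2N$, define
\[
\ft f(l,m,\bx)=E(l,m,\bx)^{-1/2}f(l+m,\bx).
\]
Then $\|\ft\|\le C\sqrt L$. Each of $J,J',J^*,J'^*$ is dominated pointwise by a sum of at most $Cn^2$ copies of $\ft$ or $\ft^*$ with permuted variables. Also $w^{\pm1}\le L$.

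Consider a set $S$ of variables of $\ft f$. If it contains both or neither of $l,m$, the constraint in $[\ft f]$ is a constraint of the same kind on $f$, and we get the bound $C\sqrt L[f]$. If it contains exactly one, the constraint determines $l$ from $(l+m,\bx)$. We then get the bound $\sqrt2\|E^{-1/2}f\|_{\ell^2}\le C\sqrt L[f]$, by \eqref{low}. A constraint on $\ft^*f$ is always a constraint on $f$. Hence
\[
[\ft f]+[\ft^*f]\le C\sqrt L\,[f].
\]
Since $[\varphi_k^R]\le C/R$, the claim follows by iterating $O(\Lambda^{14})$ times.
\end{proof}

We can now define the correctors, the corrected modes and two effective viscosities:
\begin{gather*}
\chi_k^R=|k|E^{-1/2}\sQ\varphi_k^R,\qquad F_k^R=\eta_k+\chi_k^R,\\
\nu_k(R)=1+\la\varphi_k,\sQ\varphi_k^R\ra,\qquad\tnu_k(R)=|k|^{-2}\|F_k^R\|_1^2=1+\|\sQ\varphi_k^R\|_0^2 .
\end{gather*}
Both viscosities are real and even in $k$, and $\overline{F_k^R}=F_{-k}^R$. Define the quadratic map $B^{<R}$ by $-gB^{<R}(\eta)_k=\rho(\sqrt E/R)\cA\eta_k$. The component of $\cL\chi_k^R$ in the first chaos is $-\la\cA\eta_k,\chi_k^R\ra\eta_k$. Therefore
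\begin{equation}\label{FD}
\cL F_k^R=-\nu_k(R)|k|^2\eta_k-gB^{<R}(\eta)_k+\fr_k^R,\qquad\fr_k^R=|k|E^{1/2}\big(1-(1-\sT)\sQ\big)\varphi_k^R .
\end{equation}
By Lemma \ref{expand}, $\fr_k^R$ is even and $|k|^{-1}\|\fr_k^R\|_{-1}$ is negligible. By Lemma \ref{spread} and \eqref{low},
\begin{equation}\label{small}
\|\chi_k^R\|_0+[E^{1/2}\chi_k^R]+[E^{-1/2}\fr_k^R]\le\Theta|k|/R .
\end{equation}
The same facts show that, for unit vectors $f$ of the second chaos,
\begin{equation}\label{local}
\la f,\sR\varphi_k^R\ra\text{ is negligible if $f$ is supported in }\{\sqrt E\le2Re^{-b}\}.
\end{equation}

The next lemma is where the radial symmetry of the cut-off is needed.

\begin{lem}\label{iso}
Let $\nu(R)=\nu_{(1,0)}(R)$. Then $\nu_k(R)-\nu(R)$ is negligible, uniformly for $R\le N$ and $|k|\le Re^{-b}$.
\end{lem}
\begin{proof}
Expand $\sQ$ into monomials, and expand each sum over $i<j$ in \eqref{A+}. This writes $\la\varphi_k,\sQ\varphi_k^R\ra$ as a linear combination of diagrams, whose coefficients do not depend on $k$ and have total size at most $\Theta$. In a diagram, $k$ splits into two momenta, $O(\Lambda^{14})$ splittings and mergings follow, and the last two momenta merge into $k$. Every intermediate state has at least two momenta.

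Choose a spanning tree of this connected graph, and let $\bx\in(\mathbb Z^2)^j$ list the momenta of the other internal lines. Every internal momentum is a combination of $k,x_1,\dots,x_j$ with coefficients $0,\pm1$. The value of the diagram is $\sum_\bx D(k,\bx)$, where $D$ is the product of the vertex factors and the multipliers. The function $D$ is defined for real arguments and is invariant under simultaneous rotations. So $\int D(\hat k,\bx)d\bx$ does not depend on $k$, and it suffices to prove
\begin{equation}\label{riemann}
\Big|\sum_\bx D(k,\bx)-\int D(\hat k,\bx)d\bx\Big|\le\Theta(|k|/R)^{1/2}.
\end{equation}

Let $D^+$ be the majorant of $D$ from Lemma \ref{spread}. It is the product of $L$ for each multiplier and $CE^{-1/2}$ for each vertex, with $E$ evaluated on the side with more lines. It is restricted to momenta of length at most $2N$, and to $\sqrt E\ge R/4$ in the first state. The proof of Lemma \ref{spread} and \eqref{low} give
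\begin{equation}\label{bad}
\sum_\bx D^+\le\Theta,\qquad\sum_\bx D^+1_{\{\text{some internal momentum has length}\le s\}}\le\Theta s/R .
\end{equation}
The same bounds hold for the integrals of $D^+(\hat k,\cdot)$. Indeed, let $[f]^2$ now be the largest essential supremum of the density of $\sum_{i\in S}k_i$ under the measure $|f|^2$. The only sum estimated in those proofs was $\sum_{l}|l|^{-2}\le CL$. A state of total momentum $\hat k$ has $E\ge1/n$, so this sum is replaced by $\int_{|l|\le2N}(|l|^2\vee n^{-1})^{-1}dl\le CL$.

Put $s=\sqrt{R|k|}$ and $\delta=Cn|k|$, so that $n\delta/s$ is negligible. When $(k,\bx)$ is replaced by $(\hat k,\bx')$, with $\bx'$ in the unit cell of $\bx$, each internal momentum moves by at most $\delta$. By \eqref{bad}, the points $\bx$ with an internal momentum of length at most $s$, and their cells, contribute at most $\Theta s/R$ to \eqref{riemann}.

At the other points, each factor of $D$ changes by at most $Cn\delta/s$ times its majorant. This is clear for the powers of $E$, for $w^{\pm1}$, and for the Lipschitz cut-offs. For $c(l,m)/|l+m|$ it follows from \eqref{c}, written with $|l|\le|m|$. At the two end vertices, the length $|k|$ cancels and the direction $\hat k$ is unchanged. These points thus contribute at most $\Theta\delta/s$, which proves \eqref{riemann}.
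\end{proof}

\begin{lem}\label{leak}
Let $\ell_R\ge2b$ and $|k|\le Re^{-b}$. For unit vectors $f$ of the second chaos supported in $\{\sqrt E\le2R\}$, we have $\la f,\sR\varphi_k^R\ra=\tO(\ell_R^{-1/2})$. Moreover,
\[
\nu_k(R)=\tnu_k(R)+\tO(\ell_R^{-1/2}),\qquad c\kappa^{-1}\sqrt{\ell_R}\le\tnu_k(R)\le C\kappa\sqrt{\ell_R}.
\]
\end{lem}
\begin{proof}
By \eqref{local}, we may replace $\varphi_k^R$ in the first claim by $\varphi_k^R-\varphi_k^{Re^b}$, whose norm is $O(\sqrt b)$. On its support and on that of $f$ we have $w\ge c\sqrt{\ell_R}$. The claim follows from \eqref{parity} and Lemma \ref{apriori}.

By \eqref{parity} and \eqref{local}, $\nu_k(R)-\tnu_k(R)$ equals $\la\varphi_k^{Re^{-b}}-\varphi_k^R,\sR\varphi_k^R\ra$ up to a negligible error, and the first claim applies. The bounds on $\tnu_k$ follow from Lemma \ref{apriori} and \eqref{oneloop}, since $\kappa^2=o(b)$.
\end{proof}

We next show that the two factors of a quadratic function can be corrected separately. Let $\diamond$ be the Wick product, so that $\eta_l\diamond y=a_l^*y$. Suppose that the $z_l$ all lie in the first chaos, or all in the second, that $z_l$ has total momentum $l$, and that the $y_l$ have mean zero and degree at most $n$. The tensors $z_l\otimes y_l$ have disjoint supports, and symmetrisation is a contraction. Hence
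\begin{equation}\label{tensor}
\begin{aligned}
\Big\|\sum_lz_l\diamond y_l\Big\|_{-1}^2&\le Cn^2\sum_l\min\big\{\|z_l\|_{-1}^2\|y_l\|_0^2,\ \|z_l\|_0^2\|y_l\|_{-1}^2\big\},\\
\Big\|\sum_lz_l\diamond y_l\Big\|_1^2&\le Cn^2\sum_l\big(\|z_l\|_1^2\|y_l\|_0^2+\|z_l\|_0^2\|y_l\|_1^2\big).
\end{aligned}
\end{equation}

\begin{lem}\label{leibniz}
Let $k\in\mathbb Z^2$, and let the numbers $\gamma_l$ vanish unless $0<|l|,|k-l|\le r$, where $r\le N$. Then
\[
\Big\|\sum_l\gamma_l(\cL a_l^*-a_l^*\cL)\chi_{k-l}^R\Big\|_{-1}\le\Theta\,\frac rR\Big(\sum_l|\gamma_l|^2|k-l|^2\Big)^{1/2}.
\]
\end{lem}
\begin{proof}
The commutation relations give
\[
(\cL a_l^*-a_l^*\cL)y=(\cL\eta_l)\diamond y-2\sum_mc(l,m)a_{l+m}^*a_my .
\]
For the first term use \eqref{tensor}, \eqref{small} and $\|\cL\eta_l\|_{-1}\le C\sqrt L|l|$. The sum in the second term has kernel $\sum_ic(l,k_i-l)\,y(\dots,k_i-l,\dots)$, and $|c(l,k_i-l)|\le g|k_i|$. By Cauchy--Schwarz, its $\|\cdot\|_{-1}$ norm is at most $C\sqrt n\|y\|_0$. Now sum over the $O(r^2)$ values of $l$, using \eqref{small} and Cauchy--Schwarz.
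\end{proof}

\begin{prop}\label{visc}
Let $R_j=Ne^{-jb}$. There is $C_0$ such that, for integers $j\ge\Lambda^{C_0}$ with $R_j\ge e^{2b}$ and for $|k|\le R_{j+1}$, both $\nu_k(R_j)$ and $\tnu_k(R_j)$ are equal to
\[
\Big(\frac{\pi g^2}2\log\frac N{R_j}+\tO(1)\Big)^{1/2}.
\]
\end{prop}
\begin{proof}
By Lemmas \ref{iso} and \ref{leak}, it suffices to treat $\nu^{(j)}=\nu(R_j)$. Fix $k=(1,0)$. By Lemma \ref{leak}, there is $j_0=\tO(1)$ such that
\begin{equation}\label{rough}
\Lambda^{-C}\sqrt j\le\nu^{(j)}\le\Lambda^C\sqrt j\qquad\text{for }j\ge j_0-4,\ R_j\ge e^b .
\end{equation}
In both steps below, $j\ge j_0-2$ and $R_{j+2}\ge e^b$.

{\bf Step 1.} Let $f$ be a unit vector of the second chaos, with total momentum $k$, supported in $\{R_{j+2}/2\le\sqrt E\le R_{j-1}\}$. We claim that
\begin{equation}\label{band}
\la f,\sR f\ra=1/\nu^{(j-2)}+\tO(j^{-3/2}).
\end{equation}
Put $R=R_{j-2}$ and $\nu=\nu(R)$. Write $G=\nu^{-1}E^{-1/2}f=\frac12\sum_l\gamma_la_l^*\eta_{k-l}$ with $\gamma_l=\gamma_{k-l}$. Then $\sum|\gamma_l|^2|k-l|^2=\|G\|_1^2=\nu^{-2}$. Define
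\[
X=\sum_l\gamma_la_l^*\chi_{k-l}^R,\qquad\Omega=-g\sum_l\gamma_la_l^*B^{<R}(\eta)_{k-l}.
\]
The projection of $\cL G$ onto $\cF$ is $\sum\gamma_la_l^*\cL\eta_{k-l}$. By Lemma \ref{leibniz}, \eqref{FD}, Lemma \ref{iso} and \eqref{tensor}, the projection of $\cL(G+X)$ is therefore $-\nu EG+\Omega$, with a negligible error in $\|\cdot\|_{-1}$. Set $x=E^{1/2}(G+X)$ and $\omega=E^{-1/2}\Omega$. Up to negligible errors, $\sR f=x+\sR\omega$. The vector $\omega$ lies in the third chaos, and $X$ has no component of order below $3$. Using \eqref{parity}, we obtain, again up to negligible errors,
\begin{equation}\label{second}
\la f,\sR f\ra=\la f,x\ra-\la\sR f,\omega\ra=\nu^{-1}-\la X,\Omega\ra-\|\sR\omega\|_0^2 .
\end{equation}

The momenta $m=k-l$ that occur satisfy $cR_{j+2}\le|m|\le Re^{-b}$. Thus
\[
\|B^{<R}(\eta)_m\|_{-1}^2\le C|m|^2\log(R/|m|)\le Cb|m|^2,
\]
and $\|\omega\|_0=\tO(\nu^{-1})$ by \eqref{tensor}. All momenta in $\Omega$ have length at most $R$, so Lemma \ref{apriori} gives $\|\sR\omega\|_0^2=\tO(j^{-1/2}\nu^{-2})$.

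In $\la X,\Omega\ra$, we may replace $\chi_m^R$ by its component of order $2$, restricted to momenta of length at most $R$. By Lemma \ref{leak}, that part has $\|\cdot\|_1$ norm $\tO(j^{-1/2})|m|$. By \eqref{tensor} and \eqref{small}, $\la X,\Omega\ra=\tO(j^{-1/2}\nu^{-2})$. Now \eqref{band} follows from \eqref{second} and \eqref{rough}.

{\bf Step 2.} Let $f_j=\varphi_k^{R_{j+1}}-\varphi_k^{R_j}$ and $f_j'=\varphi_k^{R_{j+2}}-\varphi_k^{R_{j-1}}$. Both have norm $O(\sqrt b)$ and are supported as in Step 1. Up to negligible errors,
\[
\nu^{(j+1)}-\nu^{(j)}=\la\varphi_k,\sR f_j\ra=\la f_j',\sR f_j\ra .
\]
Indeed, \eqref{local} applies to $\la\varphi_k-\varphi_k^{R_{j+2}},\sR f_j\ra$, and also to $\la\varphi_k^{R_{j-1}},\sR f_j\ra=\la\sR\varphi_k^{R_{j-1}},f_j\ra$. Since $f_j'=\varphi_k$ on the support of $f_j$, polarisation of \eqref{band} yields
\[
\nu^{(j+1)}-\nu^{(j)}=\la\varphi_k,f_j\ra/\nu^{(j-2)}+\tO(j^{-3/2}),\qquad\la\varphi_k,f_j\ra=O(b).
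\]
In particular the increments are $\tO(j^{-1/2})$. For $j\ge j_0$, multiply by $\nu^{(j+1)}+\nu^{(j)}=2\nu^{(j-2)}+\tO(j^{-1/2})$ to get
\[
(\nu^{(j+1)})^2-(\nu^{(j)})^2=2\la\varphi_k,f_j\ra+\tO(j^{-1}).
\]
(Recursions of this form appear in \cite{CMOW,ABK} for a diffusion in a random drift.) Sum from $j_0$. The main terms telescope, and $\sum_{j\le L}j^{-1}\le C\Lambda$. By \eqref{oneloop} and \eqref{rough}, $(\nu^{(j)})^2=2\beta jb+\tO(1)$.
\end{proof}

We turn to the behaviour of the correctors along trajectories.

\begin{lem}\label{conc}
Let $F,G$ be polynomials of degree at most $n$, each with a definite total momentum. Then
\[
\Big\|\Gamma(F,G)-\int\Gamma(F,G)d\mu\Big\|_0\le\Theta\big([E^{1/2}F]\,\|G\|_1+\|F\|_1[E^{1/2}G]\big).
\]
\end{lem}
\begin{proof}
We may assume that $F,G$ lie in chaoses of orders $d,d'$. Let $f,f'$ be the absolute values of the kernels of $E^{1/2}F,E^{1/2}G$. By the product formula, $\Gamma(F,G)$ is a sum over $1\le j\le d\wedge d'$ of Wick polynomials. Before symmetrisation, their kernels are bounded, up to a reflection of $\bx$, by $\Theta$ times
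\[
K_j(\bx,\mathbf y)=\sum_{\mathbf z=(z_1,\dots,z_j)}f(\mathbf z,\bx)f'(\mathbf z,\mathbf y).
\]
The term $j=d=d'$, if present, is the mean. Suppose that $j<d$. Then $\bx$ determines $z_1+\dots+z_j$, and Cauchy--Schwarz gives
\[
\|K_j\|_{\ell^2}^2\le\sum_m\|f1_{\{\sum z_i=m\}}\|_{\ell^2}^2\,\|f'1_{\{\sum z_i=m\}}\|_{\ell^2}^2\le[f]^2\|f'\|_{\ell^2}^2 .
\]
The case $j<d'$ is symmetric.
\end{proof}

From now on, fix $r$ and $R$ among the $R_j$ with
\[
2b\le\log r<3b,\qquad\Lambda b\le\log R<(\Lambda+1)b .
\]
By Proposition \ref{visc}, for $|k|\le L$ and $|l|\le r$,
\begin{equation}\label{nu}
\tau\nu_k(r),\ \ \tau\tnu_k(r),\ \ \tau\nu_l(R),\ \ \tau\tnu_l(R)\quad\text{all equal}\quad\nu_*+\tO(L^{-1}).
\end{equation}
By Lemmas \ref{path} and \ref{conc} and by \eqref{small}, the following holds along $\eta$ w.o.p., for all $t\le T$ and $|k|,|l|\le L$:
\begin{equation}\label{linear}
\chi_k^r,\qquad\int_0^t\fr_k^r\,ds,\qquad\Gamma(F_k^r,F_l^r)-\tnu_k(r)|k|^21_{\{k=l\}}\qquad\text{are negligible.}
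\end{equation}
Lemma \ref{apriori}, applied to $\varphi_k^r-\varphi_k^R$, gives $\|\chi_k^r-\chi_k^R\|_1^2=\tO(L^{-1/2})|k|^2$. So, in the same sense,
\begin{equation}\label{diff}
\Gamma(\chi_k^r-\chi_k^R)=\tO(L^{-1/2})|k|^2 .
\end{equation}
These statements remain true after composition with $\sP$, which preserves all the norms involved.

Call a quantity \emph{tiny} if it is $O(R^{-c})$ for some $c>0$. It stays tiny when multiplied by $\Theta r^C$. For a polynomial $G$ of degree at most $2$ in $(\eta_l)_{|l|\le r}$, define its forward and backward corrections
\[
G^+=G+\sum_l(a_lG)\diamond\chi_l^R,\qquad G^-=\sP\big((\sP G)^+\big).
\]
They are real if $G$ is real.

\begin{lem}\label{dress}
Fix $C$. W.o.p., for all families $(G_t)$ of such polynomials whose coefficients have $C^1([0,T])$ norm at most $r^C$, the following are tiny along $\eta$, uniformly in $t\le T$:
\begin{gather*}
G^\pm-G,\qquad\partial_t(G^\pm-G),\qquad\Gamma(G^\pm)-\sum_l\tnu_l(R)|l|^2|a_lG|^2,\\
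\int_0^t\Big(\cL G^++\cL^*G^-+2\sum_l\nu_l(R)|l|^2a_l^*a_lG\Big)ds .
\end{gather*}
Here $\partial_t$ acts on the coefficients.
\end{lem}
\begin{proof}
We omit the superscript $R$. There are $O(r^4)$ Wick monomials, and we apply Lemma \ref{path} to the errors attached to each of them. The first two claims follow from \eqref{small}.

For $G={:}\eta_l\eta_m{:}$ we have $G^+=G+a_l^*\chi_m+a_m^*\chi_l$, and hence
\[
a_kG^+=\eta_l\,a_kF_m+\eta_m\,a_kF_l+\epsilon_k,\qquad
\epsilon_k=1_{\{k=l\}}\chi_m+1_{\{k=m\}}\chi_l-a_k(a_{-l}\chi_m+a_{-m}\chi_l).
\]
Since $\|a_{-l}\chi_m\|_1\le n[E^{1/2}\chi_m]$, \eqref{small} shows that $\sum_k|k|^2|\epsilon_k|^2$ has a tiny mean. By hypercontractivity it has a tiny $L^2$ norm. Thus, for general $G$, the gradient $(a_kG^+)_k$ equals $(\sum_la_lG\,a_kF_l)_k$ up to an error that is tiny in the norm defining $\Gamma$. By Lemma \ref{conc}, $\Gamma(F_l,F_m)-\tnu_l|l|^21_{\{l=m\}}$ is tiny. This proves the third claim for $G^+$, and composition with $\sP$ proves it for $G^-$.

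For $G=\eta_l$, the function $\cL G^++\cL^*G^-$ is twice the odd part of $\cL F_l$. By \eqref{FD}, this is exactly $-2\nu_l|l|^2\eta_l$. For $G={:}\eta_l\eta_m{:}$, it is twice the even part of $\cL G^+$. By Lemma \ref{leibniz} and \eqref{FD}, this is $-2(\nu_l|l|^2+\nu_m|m|^2)G$, up to an error that is tiny in $\|\cdot\|_{-1}$. The time integral of that error is tiny by Lemma \ref{path}. Time-dependent coefficients are handled by integration by parts.
\end{proof}

Let $u=\Pi_Lu^0$. Since $u^0$ is smooth, $u-u^0$ and $\partial_tu+\nu_*Au+B(u)$ are negligible in every Sobolev norm. Define the path functionals
\[
Z=\eta-\sqrt L\,u,\qquad\cN=\sum_{|l|\le r}|l|^{-2}|Z_l|^2 .
\]
By Lemma \ref{path}, w.o.p.
\begin{equation}\label{crude}
\sup_{t\le T}\max_l|Z_l(t)|\le CL .
\end{equation}
All cut-offs equal $1$ on momenta of length $O(L)$. So, for $|k|\le L$,
\begin{equation}\label{expandB}
B^{<r}(\eta)_k=LB(u)_k+\sqrt L\big(B(u,Z)+B(Z,u)\big)_k+B^{<r}(Z)_k .
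\end{equation}

The following estimate takes the place of the energy estimates for the controlled equation in \cite{DXZZ}. Its proof is a pathwise form of Yau's relative entropy method \cite{Y}. Sharp entropy bounds were used to obtain non-equilibrium fluctuations of particle systems by Jara and Menezes \cite{JM}.

\begin{prop}\label{stab}
Let $1\le p\le L$ and $h=h^N\in\mathcal U_N^M$. With $\bP^h$-probability tending to $1$,
\[
\int_0^T\cN dt+\max_{|k|\le L}\ \sup_{t\le T}\frac1{|k|}\Big|\int_0^tB^{<r}(Z)_k\,ds\Big|\le Cp+\tO(1).
\]
\end{prop}
\begin{proof}
There are three steps.

{\bf Step 1. An exponential inequality.} Put
\[
\Phi_t=\sqrt L\,(u(t),\eta)-\frac L2|u(t)|^2,\qquad\Psi_t=\Phi_t-\sqrt L\sum_ku_{-k}(t)\,\sP\chi_k^r .
\]
Let $G_t$ be a real family as in Lemma \ref{dress}, and let $K$ be a constant. Both will be chosen in Step 3. For real $f_t$, write
\[
\cH f=(\partial_t+\tau\cL)f+\tau\Gamma(f),\qquad\cH^*f=(-\partial_t+\tau\cL^*)f+\tau\Gamma(f).
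\]
With $f=G^+$ and $f^*=G^-+\Psi$, define
\begin{align*}
\mathcal E_t&=\exp\Big(f_t(\eta(t))-f_0(\eta(0))-\int_0^t\cH f\,ds\Big),\\
\mathcal E_t^*&=\exp\Big(f_0^*(\eta(0))-f_t^*(\eta(t))-\int_0^t\cH^*f^*ds\Big).
\end{align*}
Under $\bP$, these are terminal values of exponential local martingales, for the process and for its reversal on $[0,t]$ respectively. Hence $\mathbb E_{\bP}[\mathcal E_t|\eta(0)]\le1$ and $\mathbb E_{\bP}[\mathcal E_t^*|\eta(t)]\le1$.

Let $D=d\bP^0/d\bP$, which is a function of $\eta(0)$, and let $D_t=\exp(\Phi_t(\eta(t))+\frac14|\Pi_KZ(t)|^2)$. Under $e^{\Phi_t}\mu$ the vector $Z$ is standard Gaussian, so $\mathbb E_{\bP}D_t\le C_K$. Set $\Xi_t=\log(\mathcal E_t\mathcal E_t^*D_t/D)$. By Cauchy--Schwarz,
\begin{equation}\label{exp}
\mathbb E_{\bP^0}e^{\Xi_t/2}=\mathbb E_{\bP}\big[(D\mathcal E_t)^{1/2}(D_t\mathcal E_t^*)^{1/2}\big]\le C_K .
\end{equation}

{\bf Step 2. A lower bound for $\Xi$.} All statements in this step hold w.o.p., uniformly in $t$. The differences $\log D-\Phi_0(\eta(0))$, $\Psi-\Phi$ and $G^+-G^-$ are negligible. Therefore
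\begin{equation}\label{Xi}
\Xi_t=\tfrac14|\Pi_KZ(t)|^2-\int_0^t(\cH f+\cH^*f^*)ds+O(1),
\end{equation}
and the integrand equals
\[
\cH^*\Psi+\partial_t(G^+-G^-)+\tau(\cL G^++\cL^*G^-)+2\tau\Gamma(\Psi,G^-)+\tau\Gamma(G^+)+\tau\Gamma(G^-).
\]
In estimating it, we omit terms whose time integrals are negligible by \eqref{linear} or Lemma \ref{dress}.

Applying $-\sP$ to \eqref{FD} gives
\[
\cL^*(\eta_k-\sP\chi_k^r)=-\nu_k(r)|k|^2\eta_k+gB^{<r}(\eta)_k-\fr_k^r .
\]
By \eqref{nu} and \eqref{linear}, $\tau\Gamma(\Psi)=L\nu_*(Au,u)+\tO(1)$, and
\[
\tau\cL^*\Psi=-L\nu_*(Au,u)-\sqrt L\,\nu_*(Au,Z)+(u,B^{<r}(\eta))+\tO\big(1+L^{-1/2}\cN^{1/2}\big).
\]
This is where the precision of \eqref{nu} is first used. Also $-\partial_t\Phi=-\sqrt L(\partial_tu,Z)$. By \eqref{expandB} and the antisymmetry of $B$,
\[
(u,B^{<r}(\eta))=V-\sqrt L\,(B(u),Z),\qquad V:=(u,B^{<r}(Z)).
\]
The terms of order $L$ cancel. Those of order $\sqrt L$ add up to $-\sqrt L(\partial_tu+\nu_*Au+B(u),Z)$, which is negligible. Thus
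\begin{equation}\label{HPsi}
\cH^*\Psi\le V+\cN+\tO(1).
\end{equation}

Next, $\Psi-\Phi^-=-\sqrt L\sum u_{-k}\sP(\chi_k^r-\chi_k^R)$, so $\tau\Gamma(\Psi-\Phi^-)=\tO(1)$ by \eqref{diff}. Lemma \ref{dress} and \eqref{nu} give $\tau\Gamma(G^\pm)\le C\Gamma(G)+1$. We evaluate $\Gamma(\Phi^-,G^-)$ by polarisation in Lemma \ref{dress}, and bound $\Gamma(\Psi-\Phi^-,G^-)$ by Cauchy--Schwarz. This gives
\[
2\tau\Gamma(\Psi,G^-)\le\sum_l\lambda_l\sqrt L\,u_l\,a_lG+C\Gamma(G)+\tO(1),\qquad\lambda_l:=2\tau\nu_l(R)|l|^2,
\]
where \eqref{nu} was used to replace $\tnu_l$ by $\nu_l$. By Lemma \ref{dress}, $\tau(\cL G^++\cL^*G^-)$ may be replaced by $-\sum_l\lambda_l(\eta_l-a_{-l})a_lG$. Define
\[
\mathcal SG=\sum_l\lambda_l(Z_l-a_{-l})a_lG .
\]
Inserting these bounds and \eqref{HPsi} in \eqref{Xi}, we find a constant $C_1$, independent of $G$ and $K$, such that
\begin{equation}\label{Xi2}
\Xi_t\ge\tfrac14|\Pi_KZ(t)|^2+\int_0^t\big(\mathcal SG-V-\cN-C_1\Gamma(G)\big)ds-\tO(1).
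\end{equation}

{\bf Step 3. The choice of $G$.} The operator $\mathcal S$ multiplies $Z_lZ_m-1_{\{l=-m\}}$ by $\lambda_l+\lambda_m$, which is at least $|l|^2+|m|^2$. Let $U$ be $0$, or one of the functions $\pm|k|^{-1}{\rm Re}\,B^{<r}(Z)_k$ and $\pm|k|^{-1}{\rm Im}\,B^{<r}(Z)_k$ with $|k|\le L$. For a constant $\alpha$, take
\[
G=\mathcal S^{-1}\Big(V+U+\alpha\sum_{|l|\le r}|l|^{-2}(|Z_l|^2-1)\Big).
\]
This family satisfies the assumptions of Lemma \ref{dress}. Since $|c(l,m)|\le g|l+m|$,
\[
|l|\,|a_l\mathcal S^{-1}V|\le C\sum_k|k||u_k|\,\frac{|Z_{k-l}|}{|k-l|}1_{\{0<|k-l|\le r\}} .
\]
Young's inequality gives $\Gamma(\mathcal S^{-1}V)\le C\cN$, and the same bound holds for $U$, uniformly in $k$. The last part of $G$ contributes at most $C\alpha^2\sum_{|l|\le r}|l|^{-6}|Z_l|^2$. Hence
\[
\Gamma(G)\le C_2\cN+C_2\alpha^2\big(|\Pi_KZ|^2+K^{-4}\cN\big).
\]
Take $\alpha=C_1C_2+3$, and then $K^4\ge C_1C_2\alpha^2$. Since $\sum_{|l|\le r}|l|^{-2}=\tO(1)$, \eqref{Xi2} becomes
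\begin{equation}\label{gron}
\tfrac14|\Pi_KZ(t)|^2+\int_0^t(U+\cN)ds\le\Xi_t+C\int_0^t|\Pi_KZ|^2ds+\tO(1).
\end{equation}

Let $x=Mp+10\Lambda$. By \eqref{exp}, Markov's inequality and \eqref{transfer}, with $\bP^h$-probability tending to $1$ we have $\int_0^Te^{\Xi_t/2}dt\le e^x$ for all $O(L^2)$ choices of $U$. Jensen's inequality then gives $\int_0^T\max(\Xi_t,0)dt\le Cx$. Taking $U=0$ in \eqref{gron} and applying Gronwall's lemma, we get $\int_0^T|\Pi_KZ|^2dt\le Cp+\tO(1)$.

For each $U$, the bound $\Xi_t\le2x+8\log r$ fails only on a set of times of measure at most $r^{-4}$. Off that set, \eqref{gron} gives $\int_0^t(U+\cN)ds\le Cp+\tO(1)$. By \eqref{crude}, $|U|+\cN\le r^3$, so this bound extends to every $t$. Since $\cN\ge0$, the proposition follows.
\end{proof}

It remains to identify the limit of the controlled processes.

\begin{prop}\label{mdp2}
Under \eqref{scale}, Conditions {\rm(MDP-2)} and {\rm(MDP-3)} hold.
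\end{prop}
\begin{proof}
Again there are three steps. In the first we only assume $1\le p=o(L)$.

{\bf Step 1. Decomposition.} Define $\sU=\sU(\eta):H_N\to H_L$ by
\[
(\sU h)_k=\sqrt{\tau/\nu_*}\,\frac1{|k|}\sum_l|l|\,(a_lF_k^r)\,h_l,\qquad|k|\le L .
\]
The entries of $\sU\sU^*$ are $\tau\Gamma(F_l^r,F_k^r)/(\nu_*|k||l|)$. Let $\sigma$ be the first time at which $\|\sU\sU^*-1\|\ge L^{-1/2}$, with $\sigma=\infty$ if there is none in $[0,T]$. By \eqref{nu} and \eqref{linear}, $\sigma=\infty$ w.o.p.

Let $h\in\mathcal U_N^M$, and evaluate all functionals along $\eta^h$. Define $\mathcal R$ by
\begin{equation}\label{decomp}
Z(t)+\int_0^t\mathfrak L_sZ\,ds=Z(0)+\sqrt{2\nu_*}A^{1/2}\int_0^t\sU\,(dW+\sqrt p\,h\,ds)+\mathcal R(t).
\end{equation}
We claim that, with probability tending to $1$,
\begin{equation}\label{rem}
\sup_{t\le T}\|\mathcal R(t)\|_{H^{-7}}\le L^{-1/2}\big(Cp+\tO(1)\big)=o(\sqrt p).
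\end{equation}
For $|k|\le L$, apply It\^o's formula to $F_k^r$, and use \eqref{FD}, \eqref{linear}, \eqref{expandB} and \eqref{NS}. Up to negligible terms,
\[
\mathcal R_k(t)=(\nu_*-\tau\nu_k(r))|k|^2\int_0^t\eta_k\,ds-L^{-1/2}\int_0^tB^{<r}(Z)_k\,ds .
\]
Proposition \ref{stab} bounds the second term and gives $\int_0^T|\eta_k|ds\le C|k|\sqrt L$. With \eqref{nu}, we get $|\mathcal R_k|\le|k|^3L^{-1/2}(Cp+\tO(1))$. The modes $|k|>L$ carry no stochastic integral in \eqref{decomp}, and by \eqref{crude} the other terms are $O(L)$ in $H^{-4}$. So $(1-\Pi_L)\mathcal R$ is $O(L^{-2})$ in $H^{-7}$. This proves \eqref{rem}.

{\bf Step 2. Proof of (MDP-2).} Up to negligible terms, $Y^{N,h}=Z/\sqrt p$ and $Z(0)=\xi+\sqrt p\int_{-1}^0h\,ds$. The vector $\xi$ has bounded second moment in $H^{-7}$. By Doob's inequality, so does $A^{1/2}\int_0^{\cdot\wedge\sigma}\sU\,dW$ in $C([0,T];H^{-7})$. Both vanish after division by $\sqrt p$. Put
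\[
\zeta^N=\Big(\int_{-1}^0h\,ds,\ 1_{[0,\sigma)}\sU h\Big).
\]
Then $\|\zeta^N\|_{\mathbb H}\le(1+L^{-1/2})\|h\|$. Divide \eqref{decomp} by $\sqrt p$ and apply $\mathcal K$. By \eqref{rem}, $Y^{N,h}-\mathcal G_0(\zeta^N)\to0$ in probability.

{\bf Step 3. Proof of (MDP-3).} Given $\zeta=(x,\bar h)$, use the control $h^N=\Pi_Nx$ on $[-1,0)$ and the feedback
\[
h^N(t)=1_{\{t<\sigma\}}\,\sU(\eta(t))^*\,\Pi_L\bar h(t)\qquad\text{on }[0,T].
\]
Before $\sigma$ the closed-loop equation has locally Lipschitz coefficients, and $\|h^N\|\le(1+L^{-1/2})\|\zeta\|_{\mathbb H}$. The energy identity excludes explosion, so there is a strong solution and $h^N$ is adapted to $W$. The second component of $\zeta^N$ is $1_{[0,\sigma)}\sU\sU^*\Pi_L\bar h$. Hence $\zeta^N\to\zeta$ in probability, and Step 2 applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{clt}]
Take $p=1$ and $h=0$ in \eqref{decomp} and \eqref{rem}. Then
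\[
\sqrt L\,(u^N-u^0)-\mathcal K\Big(\xi+\sqrt{2\nu_*}A^{1/2}\int_0^{\cdot\wedge\sigma}\sU\,dW\Big)\to0
\]
in $\mathbb U$, in probability. Consider the continuous martingale that equals $W$ on $[-1,0]$ and $\xi+\int_0^{t\wedge\sigma}\sU\,dW$ on $[0,T]$. The brackets of its coordinates converge in probability to those of a cylindrical Wiener process on $H$. By the martingale central limit theorem \cite[Theorem 7.1.4]{EK}, any finite set of its coordinates converges in law to the corresponding coordinates of that process. Doob's inequality controls the remaining modes in $H^{-6}$, uniformly in $N$. The value of the limit at time $0$ is a white noise independent of the later increments. The theorem follows from the continuity of $\mathcal K$.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{AW} B. J. Alder and T. E. Wainwright, Decay of the velocity autocorrelation function, {\it Phys. Rev. A} 1 (1970).

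\bibitem{ABK} S. Armstrong, A. Bou-Rabee and T. Kuusi, Superdiffusive central limit theorem for a Brownian particle in a critically-correlated incompressible random drift, arXiv:2404.01115.

\bibitem{BoD} M. Bou\'e and P. Dupuis, A variational representation for certain functionals of Brownian motion, {\it Ann. Probab.} 26 (1998).

\bibitem{BuD} A. Budhiraja and P. Dupuis, {\it Analysis and Approximation of Rare Events}, Springer, 2019.

\bibitem{BDG} A. Budhiraja, P. Dupuis and A. Ganguly, Moderate deviation principles for stochastic differential equations with jumps, {\it Ann. Probab.} 44 (2016).

\bibitem{CGT} G. Cannizzaro, M. Gubinelli and F. Toninelli, Gaussian fluctuations for the stochastic Burgers equation in dimension $d\ge2$, {\it Comm. Math. Phys.} 405 (2024).

\bibitem{CK} G. Cannizzaro and J. Kiedrowski, Stationary stochastic Navier--Stokes on the plane at and above criticality, {\it Stoch. Partial Differ. Equ. Anal. Comput.} 12 (2024).

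\bibitem{CKM} G. Cannizzaro, T. Klose and Q. Moulard, Superdiffusive central limit theorem for a class of driven diffusive systems at the critical dimension, arXiv:2601.05945.

\bibitem{CMT} G. Cannizzaro, Q. Moulard and F. Toninelli, Superdiffusive central limit theorem for the stochastic Burgers equation at the critical dimension, arXiv:2501.00344.

\bibitem{CMOW} G. Chatzigeorgiou, P. Morfe, F. Otto and L. Wang, The Gaussian free-field as a stream function: asymptotics of effective diffusivity in infra-red cut-off, {\it Ann. Probab.} (2025).

\bibitem{DXZZ} Z. Dong, J. Xiong, J. Zhai and T. Zhang, A moderate deviation principle for 2-D stochastic Navier--Stokes equations driven by multiplicative L\'evy noises, {\it J. Funct. Anal.} 272 (2017).

\bibitem{EMY} R. Esposito, R. Marra and H.-T. Yau, Navier--Stokes equations for stochastic particle systems on the lattice, {\it Comm. Math. Phys.} 182 (1996).

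\bibitem{EK} S. N. Ethier and T. G. Kurtz, {\it Markov Processes: Characterization and Convergence}, Wiley, 1986.

\bibitem{FNS} D. Forster, D. R. Nelson and M. J. Stephen, Large-distance and long-time properties of a randomly stirred fluid, {\it Phys. Rev. A} 16 (1977).

\bibitem{GHW} B. Gess, D. Heydecker and Z. Wu, Landau--Lifshitz--Navier--Stokes equations: large deviations and relationship to the energy equality, arXiv:2311.02223.

\bibitem{GJ} M. Gubinelli and M. Jara, Regularization by noise and stochastic Burgers equations, {\it Stoch. Partial Differ. Equ. Anal. Comput.} 1 (2013).

\bibitem{GP} M. Gubinelli and N. Perkowski, The infinitesimal generator of the stochastic Burgers equation, {\it Probab. Theory Related Fields} 178 (2020).

\bibitem{J} S. Janson, {\it Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

\bibitem{JM} M. Jara and O. Menezes, Non-equilibrium fluctuations of interacting particle systems, arXiv:1810.09526.

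\bibitem{JP} R. Jin and N. Perkowski, Fractional stochastic Landau--Lifshitz Navier--Stokes equations in dimension $d\ge3$: existence and (non-)triviality, arXiv:2403.04911.

\bibitem{KRYZ} S. Kotitsas, M. Romito, Z. Yang and X. Zhu, Gaussian fluctuations for the stochastic Landau--Lifshitz Navier--Stokes equation in dimension $d\ge2$, arXiv:2512.04567.

\bibitem{LRY} C. Landim, J. A. Ram\'irez and H.-T. Yau, Superdiffusivity of two dimensional lattice gas models, {\it J. Stat. Phys.} 119 (2005).

\bibitem{LY} C. Landim and H.-T. Yau, Fluctuation-dissipation equation of asymmetric simple exclusion processes, {\it Probab. Theory Related Fields} 108 (1997).

\bibitem{M} Q. Moulard, Superdiffusive invariance principle for the two-dimensional asymmetric simple exclusion process, arXiv:2610.18847.

\bibitem{PR} D. W. Peaceman and H. H. Rachford, The numerical solution of parabolic and elliptic differential equations, {\it J. Soc. Indust. Appl. Math.} 3 (1955).

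\bibitem{QY} J. Quastel and H.-T. Yau, Lattice gases, large deviations, and the incompressible Navier--Stokes equations, {\it Ann. of Math.} 148 (1998).

\bibitem{WZZ} R. Wang, J. Zhai and T. Zhang, A moderate deviation principle for 2-D stochastic Navier--Stokes equations, {\it J. Differential Equations} 258 (2015).

\bibitem{Y} H.-T. Yau, Relative entropy and hydrodynamics of Ginzburg--Landau models, {\it Lett. Math. Phys.} 22 (1991).

\end{thebibliography}

\end{document}
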